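\documentclass[12pt]{amsart}

\usepackage{amssymb, amsmath}
\usepackage[margin=3 cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathcal{B}}

\begin{document}

\title[Gaps for the skew-shift]{Dominated splittings and gaps in the spectrum of the skew-shift Schr\"odinger operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for almost every frequency, the Schr\"odinger operator with skew-shift cosine potential has arbitrarily many spectral gaps at suitable, arbitrarily small couplings. This disproves the conjecture, recorded by J. Bourgain, that its spectrum is an interval at every coupling.
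\end{abstract}

\maketitle

\section{Introduction}

This article shows that the spectrum of the skew-shift Schr\"odinger operator need not be an interval. Let $\alpha$ be irrational, let $\lambda>0$, and let $\mathrm{T}(x,y)=(x+\alpha,y+x)$ be the skew-shift on $\mathbb{T}^2=\R^2/\mathbb{Z}^2$. Sampling $2\lambda\cos(2\pi y)$ along the orbits of $\mathrm{T}$ gives the operators
\begin{equation} \label{eq_op}
[H_{x,y}\psi]_n=\psi_{n+1}+\psi_{n-1}+2\lambda\cos\Big(2\pi\Big(y+nx+\frac{n(n-1)}{2}\alpha\Big)\Big)\psi_n
\end{equation}
on $\ell^2(\mathbb{Z})$. As $\mathrm{T}$ is minimal, they all have the same spectrum $\Sigma=\Sigma(\alpha,\lambda)$. A {\em gap} is a bounded component of $\R\setminus\Sigma$.

With a linear phase in place of the quadratic one, (\ref{eq_op}) is the almost Mathieu operator, whose spectrum is a Cantor set \cite{AJ}. Cantor structure is now known for all analytic one-frequency potentials wherever the Lyapunov exponent is positive \cite{GJY}. The quadratic phase has long been expected to act like a random potential instead. Specifically, for Diophantine $\alpha$ and {\em every} $\lambda>0$, it has been conjectured that the Lyapunov exponent is positive, that Anderson localization holds, and that {\em the spectrum has no gaps}. See \cite[Chapter 15]{Bourgain}, and \cite{Krueger_intervals, HLS} for further discussion.

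Several results support this picture. At large coupling, Bourgain, Goldstein, and Schlag proved positivity of the Lyapunov exponent, and localization for most parameters \cite{BGS}. The result closest to ours is due to Kr\"uger, who showed that at large coupling $\Sigma$ contains large intervals \cite{Krueger_intervals}. He also showed that gaps are absent at every coupling in two related models: the analogue of (\ref{eq_op}) on the unit circle \cite{Krueger_opuc}, and potentials with phase $n^\rho$ for non-integer $\rho$ \cite{Krueger_rho}. For multi-frequency shifts, interval spectrum at large coupling was obtained in \cite{GSV}. In the other direction, Avila, Bochi, and Damanik proved Cantor spectrum over the skew-shift for a generic continuous sampling function of both variables \cite{ABD}. Their argument perturbs the sampling function, so it gives no information on (\ref{eq_op}). To our knowledge, no gap of (\ref{eq_op}) has been found before.

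We approach the question through the dynamical description of the spectrum. By a theorem of Johnson \cite{Johnson}, extended to singular Jacobi operators by Marx \cite{Marx}, the resolvent set consists of the energies at which the transfer matrix cocycle has a dominated splitting. Part of our argument resembles the picture in \cite{Marx}: the two sections of the splitting are the Weyl $m$-functions, they can be controlled by cone fields, and their transversality is what keeps an energy out of the spectrum.

For $K\in\mathbb{N}$, let $\Lambda_K(\alpha)$ be the set of $\lambda>0$ for which $\Sigma(\alpha,\lambda)$ has at least $K$ gaps. This set is open, since $\Sigma$ depends continuously on $\lambda$.

\begin{theorem} \label{thm_main}
Let $K\in\mathbb{N}$.
\begin{itemize}
\item[(i)] If the continued fraction of $\alpha$ has unbounded partial quotients, then $\Lambda_K(\alpha)$ contains arbitrarily small couplings.
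\item[(ii)] For Lebesgue almost every $\alpha$,
\begin{equation*}
\liminf_{r\to0+}\frac{1}{\log(1/r)}\int_{\Lambda_K(\alpha)\cap[r,1]}\frac{\ud\lambda}{\lambda}>0 .
\end{equation*}
\item[(iii)] For every sufficiently small $\lambda>0$, there is a non-empty open interval such that $\lambda\in\Lambda_K(\alpha)$ for all irrational $\alpha$ in it.
\end{itemize}
\end{theorem}

\begin{remark}
\begin{itemize}
\item[(i)] Almost every $\alpha$ is Diophantine and has unbounded partial quotients. Moreover, a single partial quotient above an absolute constant already produces a gap at some coupling (Theorem \ref{thm_scaled}). The conjecture therefore also fails for a dense set of quadratic irrationals.
\item[(ii)] We do not decide whether gaps occur when all partial quotients are small, as for the golden mean, or when the coupling is large. The conjectures on the Lyapunov exponent and on localization are not affected.
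\end{itemize}
\end{remark}

The gaps appear just above the energy $2$. If $\alpha$ is close to a rational, the Weyl sums of the potential have widely separated stationary points, a fact going back to Hardy and Littlewood \cite{HL}. Near each of them, a rescaling of $2-H_{x,y}$ approaches
\begin{equation} \label{eq_modelop}
-\frac{\ud^2}{\ud s^2}+g\cos\Big(\theta+\frac{s^2}{2}\Big) ,
\end{equation}
where $\theta$ can take any value. For large $|s|$, the oscillating potential acts like $-g^2/(2s^2)$. It binds infinitely many states once $g$ exceeds
\begin{equation*}
g_0:=1/\sqrt2 .
\end{equation*}
Thresholds of this kind, and the Riccati substitutions that reveal them, are classical in oscillation theory \cite{Willett, Wong}. The new point is that, for $g$ slightly above $g_0$, the eigenvalues move too little with $\theta$ to cover a left neighborhood of zero. This rests on an explicit estimate at $g=g_0$, Lemma \ref{lem_key}, which is verified by hand.

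Sec. \ref{sec_cocycles} recalls Johnson's theorem, introduces the scaling, and reduces Theorem \ref{thm_main} to the more precise Theorem \ref{thm_scaled}. In Sec. \ref{sec_limit} we pass to the limit (\ref{eq_modelop}). The core of the argument is Sec. \ref{sec_domination}, which treats the limit equation. Sec. \ref{sec_end} combines the two.

\section{Skew-shift cocycles} \label{sec_cocycles}

Solutions of $H_{x,y}\psi=E\psi$ are generated by the cocycle $(\mathrm{T},A^E)$, where
\begin{equation*}
A^E(x,y)=\begin{pmatrix}E-2\lambda\cos(2\pi y)&-1\\1&0\end{pmatrix} .
\end{equation*}
A {\em dominated splitting} is a continuous invariant splitting of the fibers into two lines, such that some iterate expands the first line strictly more than the second at every point. Since $\det A^E=1$, this is the same as uniform hyperbolicity. We use Johnson's theorem in the following form; see \cite{Johnson, Zhang}, and \cite[Sec. 3]{Marx} for an outline of the proof.

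\begin{theorem}[Johnson] \label{thm_johnson}
For irrational $\alpha$ and $E\in\R$, the following are equivalent:
\begin{itemize}
\item[(a)] $E\in\Sigma$;
\item[(b)] $(\mathrm{T},A^E)$ has no dominated splitting;
\item[(c)] for some $(x,y)$, the equation $H_{x,y}\psi=E\psi$ has a non-trivial bounded solution.
\end{itemize}
\end{theorem}

Given a reduced fraction $p/q$ with $q\geq1$, put
\begin{equation} \label{eq_scales}
\delta:=\alpha-\frac pq ,\qquad \varepsilon:=q^2|\delta| ,\qquad h:=\sqrt{2\pi|\delta|} .
\end{equation}
Thus $h\leq hq=\sqrt{2\pi\varepsilon}$. We parametrize the coupling and the energy by $g,\kappa>0$ through
\begin{equation} \label{eq_param}
\lambda=\pi g\sqrt q\,|\delta|=\tfrac12 g\sqrt q\,h^2 ,\qquad E=2+h^2\kappa^2 .
\end{equation}

\begin{theorem}[Theorem \ref{thm_main} in scaled form] \label{thm_scaled}
There is $g_1\in(g_0,1)$ with the following property. For every compact interval $J\subset(g_0,g_1)$ and every $K\in\mathbb{N}$, there is $c>0$ such that, if $\alpha$ is irrational, $\varepsilon<c$ and $g\in J$, then $\Sigma(\alpha,\pi g\sqrt q\,|\delta|)$ has at least $K$ gaps of length at least $c|\delta|$ inside $(2,2+|\delta|/c)$.
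\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm_main}, assuming Theorem \ref{thm_scaled}]
Fix $J$ of positive length and an integer $a_*\geq\max\{2,1/c\}$. Let $a_n$ be the partial quotients of $\alpha$ and $p_n/q_n$ its convergents. Set $\lambda_n:=\pi|q_n\alpha-p_n|/\sqrt{q_n}$. Since $q_n^2|\alpha-p_n/q_n|<1/a_{n+1}$,
\begin{equation} \label{eq_windows}
\lambda_nJ\subset\Lambda_K(\alpha)\quad\mbox{whenever } a_{n+1}\geq a_* .
\end{equation}
As $\lambda_n\to0$, this proves (i).

The intervals in (\ref{eq_windows}) all have the same measure with respect to $\ud\lambda/\lambda$. They are disjoint, because $\lambda_n\leq\lambda_{n-1}/a_{n+1}$ and $J\subset(\frac12,1)$. For almost every $\alpha$, the indices with $a_{n+1}\geq a_*$ have positive density, and $\frac1n\log q_n\to\pi^2/(12\log2)$ \cite[Chapter 3]{EW}. Then $\frac1n\log(1/\lambda_n)$ has a finite positive limit, and (ii) follows.

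For (iii), take $p/q=0/1$ and $\alpha=\lambda/(\pi g)$ with $g\in J$.
\end{proof}

\section{The continuum limit} \label{sec_limit}

Write $e(x):=\ee^{2\pi ix}$. With (\ref{eq_param}), the equation $H_{x,y}\psi=E\psi$ becomes
\begin{equation} \label{eq_discrete}
\frac{\psi_{n+1}-2\psi_n+\psi_{n-1}}{h^2}=(W_n+\kappa^2)\psi_n ,
\end{equation}
where $W_n:=-g\sqrt q\,\re e\big(y+nx+\frac{n(n-1)}2\alpha\big)$. We compare it with
\begin{equation} \label{eq_model}
\psi''(s)=\big(g\cos(\theta+s^2/2)+\kappa^2\big)\psi(s) ,\qquad s\in\R .
\end{equation}
Guided by Theorem \ref{thm_johnson} (c), let $\B(g)$ be the set of $\kappa>0$ such that (\ref{eq_model}) has a non-trivial bounded solution for some $\theta$.

Throughout this section we consider a sequence of parameters $(\alpha,p/q,g,\kappa)$, with its index suppressed, along which
\begin{equation} \label{eq_sequence}
\varepsilon\to0 ,\qquad g\to g_*>0 ,\qquad \kappa\to\kappa_*>0 .
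\end{equation}
The denominators $q$ need not be bounded. We identify a sequence $(F_n)_{n\in\mathbb{Z}}$ with the step function $s\mapsto F_{\lfloor s/h\rfloor}$.

\begin{prop} \label{prop_transfer}
Assume (\ref{eq_sequence}), and let $\lambda$ and $E$ be given by (\ref{eq_param}).
\begin{itemize}
\item[(a)] If $\kappa_*\notin\B(g_*)$, then eventually $E\notin\Sigma$.
\item[(b)] If $\kappa_*\in\B(g_*)$, then $h^{-2}\dist(E,\Sigma)\to0$.
\end{itemize}
\end{prop}

The potentials $W_n$ have size $\sqrt q$ and need not converge, so we work with their primitives.

\begin{lemma} \label{lem_primitive}
Assume (\ref{eq_sequence}), and let the phases $(x,y)$ vary arbitrarily along the sequence. On a subsequence, there are real $\Phi_n$ with $\Phi_n-\Phi_{n-1}=hW_n$ that converge in $L^2_{\mathrm{loc}}(\R)$ to a $C^1$ function $\Phi$. Its derivative $W:=\Phi'$ is either zero or of the form
\begin{equation} \label{eq_limitpot}
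W(s)=g_*\cos\big(\theta+(s-s_0)^2/2\big) .
\end{equation}
For any given $\theta$, the phases can be chosen so that (\ref{eq_limitpot}) holds with $s_0=0$.
\end{lemma}

\begin{proof}
We may assume that $\delta$ has a fixed sign $\pm$. Let $f(s):=\ee^{\pm is^2/2}$ and $c_n:=e\big(\frac{pn^2}{2q}+\frac{pn}2\big)$. Then
\begin{equation*}
e\Big(y+nx+\frac{n(n-1)}2\alpha\Big)=e(y+n\xi)\,c_n\,f(hn) ,\qquad \xi:=x-\frac{\alpha+p}2 .
\end{equation*}
The sequence $c_n$ is $q$-periodic, and $c_{n+m}\overline{c_n}=c_m\,e(pmn/q)$. Since $p$ and $q$ are coprime, it follows that $|\sum_{n=0}^{q-1}c_ne(-jn/q)|^2=q$ for every integer $j$. Expand $c_n$ in its Fourier series, and write $\xi\in\beta+\frac1q\mathbb{Z}$ with $|\beta|\leq\frac1{2q}$. This gives
\begin{equation} \label{eq_fourier}
W_n=-g\re\Big[f(hn)\sum_{j \bmod q}\gamma_j\,e\big(n(\beta+j/q)\big)\Big] ,\qquad|\gamma_j|=1 .
\end{equation}
On a subsequence, one of two cases occurs.
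\begin{itemize}
\item[(1)] $|\beta|/h\to\infty$. Let $\mathcal{J}$ be the set of all residues modulo $q$.
\item[(2)] $2\pi\beta/h\to\mu\in\R$ and $\gamma_0\to\gamma$. Let $\mathcal{J}$ be the set of non-zero residues.
\end{itemize}
In either case, put
\begin{equation*}
Z_n:=h\sum_{j\in\mathcal{J}}\gamma_j\frac{e(n(\beta+j/q))}{e(\beta+j/q)-1} .
\end{equation*}
By orthogonality, the mean of $|Z_n|^2$ over any $q$ consecutive integers equals $h^2\sum_{j\in\mathcal{J}}|e(\beta+j/q)-1|^{-2}$. For $0<|j|\leq q/2$ we have $|e(\beta+j/q)-1|\geq2|j|/q$. Hence the non-zero residues contribute at most $h^2q^2=2\pi\varepsilon$. In case (1), the residue $j=0$ contributes at most $h^2/(16\beta^2)$. Since $hq\to0$, we conclude that $Z_n\to0$ in $L^2_{\mathrm{loc}}$.

Now consider
\begin{equation*}
\widetilde\Phi_n:=-g\re\Big[Z_{n+1}f(hn)-\sum_{m=1}^nZ_m\big(f(hm)-f(hm-h)\big)\Big] ,
\end{equation*}
where $\sum_{m=1}^n:=-\sum_{m=n+1}^0$ for $n<0$. The quotient $(\widetilde\Phi_n-\widetilde\Phi_{n-1})/h$ is exactly the part of (\ref{eq_fourier}) with $j\in\mathcal{J}$. As $f$ is locally Lipschitz, $\widetilde\Phi_n\to0$ in $L^2_{\mathrm{loc}}$. This settles case (1), with $W=0$.

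In case (2), the remaining term $j=0$ converges locally uniformly to $-g_*\re(\gamma\,\ee^{i\mu s\pm is^2/2})$, which has the form (\ref{eq_limitpot}). Adding its Riemann sums to $\widetilde\Phi_n$ gives $\Phi_n$. Finally, $x$ can be chosen so that $\beta=0$, and then $y$ so that $\gamma_0$ is any prescribed number of modulus one.
\end{proof}

For a real solution of (\ref{eq_discrete}), define
\begin{equation*}
D_n:=\frac{\psi_{n+1}-\psi_n}{h} ,\qquad X_n:=\begin{pmatrix}\psi_n\\D_n-\Phi_n\psi_n\end{pmatrix} .
\end{equation*}

\begin{lemma} \label{lem_solutions}
Along a subsequence as in Lemma \ref{lem_primitive}, suppose that $X_0$ converges. Then $\psi_n\to\psi$ locally uniformly and $D_n\to\psi'$ in $L^2_{\mathrm{loc}}$. Here $\psi$ is the solution of $\psi''=(W+\kappa_*^2)\psi$ with $(\psi,\psi'-\Phi\psi)(0)=\lim X_0$.
\end{lemma}

\begin{proof}
Equation (\ref{eq_discrete}) is equivalent to $X_{n+1}=(\mathrm{I}+hM_n)X_n$, where
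\begin{equation*}
M_n=\begin{pmatrix}\Phi_n&1\\ \kappa^2-\Phi_n^2+h\kappa^2\Phi_n&-\Phi_n+h\kappa^2\end{pmatrix} ,\qquad\det(\mathrm{I}+hM_n)=1 .
\end{equation*}
By Lemma \ref{lem_primitive}, $M_n$ converges in $L^1_{\mathrm{loc}}$ to $M=\big(\begin{smallmatrix}\Phi&1\\ \kappa_*^2-\Phi^2&-\Phi\end{smallmatrix}\big)$. Since $\|(\mathrm{I}+hM_n)^{\pm1}\|\leq1+h\|M_n\|$, the step functions $X_n$ are locally uniformly bounded. Convergence in $L^1_{\mathrm{loc}}$ implies local uniform integrability, so their linear interpolants are locally equicontinuous. Every locally uniform limit satisfies $X(s)=X(0)+\int_0^sMX$, and this equation has a unique solution. Written out, it says that $X=(\psi,\psi'-\Phi\psi)$ with $\psi''=(W+\kappa_*^2)\psi$. The convergence of $D_n$ follows from that of $X_n$ and $\Phi_n$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_transfer}]
(a) Suppose that $E\in\Sigma$ along a subsequence. Theorem \ref{thm_johnson} provides phases and non-trivial bounded real solutions of (\ref{eq_discrete}). Moving the phases along their $\mathrm{T}$-orbits, we may assume $\sup_n|\psi_n|\leq2|\psi_0|$. Apply Lemma \ref{lem_primitive}, normalize so that $\|X_0\|=1$, and pass to a subsequence on which $X_0$ converges. Lemma \ref{lem_solutions} yields a non-trivial solution of $\psi''=(W+\kappa_*^2)\psi$ with $|\psi|\leq2$. This is impossible if $W=0$. If $W$ is given by (\ref{eq_limitpot}), a translation shows that $\kappa_*\in\B(g_*)$, contrary to assumption.

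(b) It suffices to prove the claim along a subsequence of any given subsequence. Let $\psi$ be a non-trivial bounded real solution of (\ref{eq_model}) with parameters $g_*,\theta,\kappa_*$. By the two lemmas, there are phases and solutions $\psi_n$ of (\ref{eq_discrete}) converging to $\psi$.

Let $\chi$ be a smooth function that equals $1$ on $[-R,R]$ and vanishes outside $[-R-1,R+1]$, with $\chi'$ and $\chi''$ bounded independently of $R$. With $\chi_n:=\chi(hn)$, the $n$-th entry of $(H_{x,y}-E)(\chi_m\psi_m)_{m}$ is
\begin{equation*}
(\chi_{n+1}-2\chi_n+\chi_{n-1})\psi_n+h(\chi_{n+1}-\chi_n)D_n+h(\chi_n-\chi_{n-1})D_{n-1} .
\end{equation*}
Therefore,
\begin{equation*}
\limsup\,h^{-2}\dist(E,\Sigma)\leq\frac{\|\chi''\psi+2\chi'\psi'\|_{L^2}}{\|\chi\psi\|_{L^2}} .
\end{equation*}
Let $R\to\infty$. The numerator stays bounded, because $\psi$ and $\psi''$, hence also $\psi'$, are bounded. If $\psi\notin L^2$, the denominator diverges. If $\psi\in L^2$, then $\psi\in H^2$ and the numerator tends to zero. In both cases the quotient tends to zero.
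\end{proof}

\section{Domination for the limit equation} \label{sec_domination}

This section proves the following statement.

\begin{prop} \label{prop_model}
There is $g_1\in(g_0,1)$ such that, for every $g\in(g_0,g_1)$, both $\B(g)$ and $(0,\infty)\setminus\B(g)$ accumulate at zero.
\end{prop}

\subsection{Weyl sections and asymptotic directions} \label{subsec_setup}

Call the solutions of (\ref{eq_model}) with $(\psi,\psi')(0)=(1,0)$ and $(0,1)$ the {\em Neumann} and the {\em Dirichlet} solution. The potential is even in $s$, so the even and odd parts of a bounded solution are bounded solutions. Hence $\kappa\in\B(g)$ exactly when, for some $\theta$, one of these two solutions is bounded on $(0,\infty)$.

In geometric terms, the two Weyl sections at $s=0$ are mirror images. They are transverse unless they point in the Neumann or the Dirichlet direction. Our plan is to find a direction at $s=\infty$ which the Neumann and Dirichlet solutions with $\kappa=0$ miss for all $\theta$. We then steer the Weyl section into that direction by the choice of a small $\kappa$.

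Let $g\in[g_0,1]$ and $\kappa\in[0,1]$. For $s>0$, put
\begin{equation*}
t:=\frac{s^2}2 ,\qquad\tau:=\frac14\log t ,\qquad\varphi:=\theta+t ,\qquad S:=2g\sin\varphi .
\end{equation*}
To a real solution $\psi$ of (\ref{eq_model}) we attach the vector
\begin{equation} \label{eq_defv}
v=\begin{pmatrix}v_1\\v_2\end{pmatrix}:=t^{-1/4}\begin{pmatrix}\psi(s)\\2s\psi'(s)-(1+S)\psi(s)\end{pmatrix} .
\end{equation}
Using $\frac{\ud}{\ud\tau}=4t\frac{\ud}{\ud t}=2s\frac{\ud}{\ud s}$, one finds
\begin{equation} \label{eq_system}
\frac{\ud v}{\ud\tau}=\begin{pmatrix}S&1\\1-S^2+8\kappa^2t&-S\end{pmatrix}v=\big(N+8\kappa^2t\,L+Q'(\varphi)\big)v .
\end{equation}
Here $\omega:=\sqrt{2g^2-1}\in[0,1]$ and
\begin{equation*}
N:=\begin{pmatrix}0&1\\-\omega^2&0\end{pmatrix} ,\quad L:=\begin{pmatrix}0&0\\1&0\end{pmatrix} ,\quad Q(\varphi):=\begin{pmatrix}-2g\cos\varphi&0\\g^2\sin2\varphi&2g\cos\varphi\end{pmatrix} .
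\end{equation*}
Since $\|Q\|\leq3$, for $t\geq2$ we may define $w$ by $v=\big(\mathrm{I}+\frac1{4t}Q(\varphi)\big)w$. This removes the oscillating term:
\begin{equation} \label{eq_averaged}
\frac{\ud w}{\ud\tau}=\big(N+8\kappa^2t\,L+\mathcal{R}\big)w ,\qquad\|\mathcal{R}\|\leq C\big(t^{-1}+\kappa^2\big) ,
\end{equation}
with an absolute constant $C$.

\begin{lemma} \label{lem_asymptotic}
For $\kappa=0$, the limit
\begin{equation*}
z:=\lim_{\tau\to\infty}\ee^{-\tau N}v=\lim_{\tau\to\infty}\ee^{-\tau N}w
\end{equation*}
exists. The map $(\psi,\psi')(0)\mapsto z$ is a linear isomorphism which depends continuously on $(g,\theta)\in[g_0,1]\times\R/2\pi\mathbb{Z}$.
\end{lemma}

\begin{proof}
Uniformly in $\omega\in[0,1]$, we have $\|\ee^{\pm\tau N}\|\leq C(1+|\tau|)$. By (\ref{eq_averaged}), $\ee^{-\tau N}w$ solves a linear equation whose coefficient is $O((1+\tau^2)\ee^{-4\tau})$, uniformly in $(g,\theta)$. Its fundamental matrix thus converges uniformly to an invertible limit. Finally, $\ee^{-\tau N}(v-w)=O((1+\tau^2)\ee^{-4\tau})$.
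\end{proof}

We call $z$ the {\em asymptotic vector} of $\psi$. Let $z_{\mathrm N}(g,\theta)$ and $z_{\mathrm D}(g,\theta)$ be the asymptotic vectors of the Neumann and Dirichlet solutions.

\subsection{An omitted direction at the critical amplitude} \label{subsec_key}

\begin{lemma} \label{lem_key}
There is a line $\zeta\subset\R^2$ through the origin such that $z_{\mathrm N}(g_0,\theta)\notin\zeta$ and $z_{\mathrm D}(g_0,\theta)\notin\zeta$ for all $\theta$.
\end{lemma}

\begin{proof}
Let $g=g_0$ and $\kappa=0$, so that $\omega=0$ and $S=\sqrt2\sin\varphi$. Fix $\theta$. By (\ref{eq_system}), the slope $U:=v_2/v_1$ satisfies
\begin{equation} \label{eq_riccati}
4t\frac{\ud U}{\ud t}=1-(U+S)^2=\cos2\varphi-2SU-U^2 .
\end{equation}
We split the half-line at $t_0:=\pi^2/(8g_0)$. Note that
\begin{equation} \label{eq_numbers}
t_0>1.74 ,\qquad\frac{g_0}{t_0}=\frac4{\pi^2}<0.4053<\log\frac32 .
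\end{equation}

\smallskip
{\em Step 1: a cone avoided up to time $t_0$.} Sturm comparison with $\psi''=-g_0\psi$ shows that the Neumann and Dirichlet solutions have no zero for $0<s<\pi/(2\sqrt{g_0})$. Their slopes are therefore finite for $0<t<t_0$. By (\ref{eq_defv}), they satisfy
\begin{equation*}
U(0+)=\mp1-\sqrt2\sin\theta\leq1+\sqrt2 .
\end{equation*}
By (\ref{eq_riccati}), $U$ decreases wherever $U>1+\sqrt2$. Hence, for both solutions,
\begin{equation} \label{eq_step1}
U(t)\leq1+\sqrt2 ,\qquad0<t<t_0 .
\end{equation}

\smallskip
{\em Step 2: a projective coordinate for $t\geq t_0$.} Put
\begin{equation*}
a(t):=-g_0\int_t^\infty\frac{\sin(\theta+u)}{u}\,\ud u ,\qquad b(t):=-\int_t^\infty\frac{\cos(2\theta+2u)}{4u}\,\ud u .
\end{equation*}
Rotating the contour gives $\int_t^\infty\ee^{iku}\frac{\ud u}u=i\ee^{ikt}\int_0^\infty\frac{\ee^{-kr}}{t+ir}\,\ud r$ for $k>0$. In particular, $a(t)=-g_0\im(i\ee^{i(\theta+t)}F(t))$, where $F(t):=\int_0^\infty\frac{\ee^{-r}}{t+ir}\,\ud r$ is holomorphic for $\re t>0$ and $|F(t)|\leq1/\re t$. A second rotation shows that $|\int_{t_0}^\infty\ee^{iu}F(u)\frac{\ud u}u|\leq t_0^{-2}$. Thus
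\begin{equation} \label{eq_ab}
|a(t)|\leq\frac{g_0}t ,\qquad|b(t)|\leq\frac1{8t} ,\qquad\Big|\int_{t_0}^\infty\frac{a(u)}{4u}\,\ud u\Big|\leq\frac{g_0}{4t_0^2}<0.06 .
\end{equation}
For $t\geq t_0$, (\ref{eq_numbers}) gives $|a|\leq\frac{t_0}t\log\frac32$. The exponential series then yields
\begin{equation} \label{eq_exp}
\ee^{|a|}\leq\frac32 ,\qquad|\ee^{-a}-1|\leq\frac{t_0}{2t} ,\qquad0\leq\ee^{-a}-1+a\leq\frac{t_0^2}{10\,t^2} .
\end{equation}

Our coordinate is
\begin{equation*}
Y:=\frac{\ee^{-a}\,v_1}{v_2-bv_1}=\frac{\ee^{-a}}{U-b}\in\R\cup\{\infty\} .
\end{equation*}
If $0<Y(t_0)<\frac4{15}$, then $U(t_0)$ is finite and
\begin{equation*}
U(t_0)>\frac23\cdot\frac{15}4-\frac1{8t_0}>2.42>1+\sqrt2 .
\end{equation*}
By (\ref{eq_step1}) and continuity, we conclude that
\begin{equation} \label{eq_avoid}
Y(t_0)\notin\big(0,\tfrac4{15}\big)\quad\mbox{for the Neumann and Dirichlet solutions.}
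\end{equation}

Since $4ta'=2S$ and $4tb'=\cos2\varphi$, equation (\ref{eq_riccati}) turns into
\begin{equation} \label{eq_Y}
4t\frac{\ud Y}{\ud t}=\ee^{-a}+2bY+\ee^ab(b+2S)Y^2 .
\end{equation}
The last coefficient obeys $|\ee^ab(b+2S)|\leq\frac32\cdot\frac1{8t}\cdot2.91<0.55/t$.

\smallskip
{\em Step 3: transport of the interval $[0,\frac4{15}]$ to infinity.} Write $\ell:=\log(t/t_0)$. As long as $Y$ stays finite, integration of (\ref{eq_Y}) gives
\begin{equation} \label{eq_integrated}
Y(t)=Y(t_0)+\frac\ell4+I_1(t)+I_2(t) ,
\end{equation}
where
\begin{equation*}
I_1(t)=\int_{t_0}^t\frac{\ee^{-a(u)}-1}{4u}\,\ud u ,\qquad|I_2(t)|\leq\int_{t_0}^t\Big(\frac{|Y|}4+0.55\,Y^2\Big)\frac{\ud u}{4u^2} .
\end{equation*}
By (\ref{eq_ab}) and (\ref{eq_exp}),
\begin{equation} \label{eq_I1}
|I_1(t)|\leq\frac18 ,\qquad-0.06\leq I_1(\infty)\leq0.06+\frac1{80}<0.075 .
\end{equation}
If $|Y|\leq m+\ell/4$ holds on $[t_0,t]$, then the substitution $u=t_0\ee^r$ gives
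\begin{equation*}
|I_2(t)|\leq\rho(m):=\frac1{4t_0}\Big[\frac14\Big(m+\frac14\Big)+0.55\Big(m^2+\frac m2+\frac18\Big)\Big] .
\end{equation*}
We need two values:
\begin{equation*}
\rho\big(\tfrac12\big)<\frac{0.532}{6.96}<0.08 ,\qquad\rho\big(\tfrac15\big)<\frac{0.259}{6.96}<0.04 .
\end{equation*}

Suppose that $Y(t_0)\in[0,\frac4{15}]$. Since $\frac4{15}+\frac18+0.08<\frac12$, (\ref{eq_integrated}) shows that there is no first time at which $|Y|=\frac12+\frac\ell4$. So $Y$ stays finite, $|I_2|<0.08$, and the limit
\begin{equation*}
\Gamma(Y(t_0)):=\lim_{t\to\infty}\big(Y(t)-\ell/4\big)
\end{equation*}
exists. If $Y(t_0)=0$, the same argument applies with $m=\frac15$, because $\frac18+0.04<\frac15$. In that case $|I_2|<0.04$. With (\ref{eq_I1}), we obtain
\begin{equation} \label{eq_crucial}
\Gamma(0)\leq0.075+0.04<0.12<\frac4{15}-0.06-0.08\leq\Gamma\big(\tfrac4{15}\big) .
\end{equation}

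\smallskip
{\em Step 4: choice of $\zeta$.} For the solutions in Step 3,
\begin{equation*}
\frac{v_1}{v_2}=\frac{\ee^aY}{1+b\,\ee^aY}=Y+o(1) ,\qquad t\to\infty .
\end{equation*}
Moreover, $\ee^{-\tau N}v=(v_1-\tau v_2,v_2)$. Their asymptotic vectors are thus non-zero multiples of $\big(\Gamma(Y(t_0))-\frac14\log t_0,\,1\big)$. By Lemma \ref{lem_asymptotic}, $\Gamma$ is continuous on $[0,\frac4{15}]$.

Let $\zeta$ be the line spanned by $(0.12-\frac14\log t_0,\,1)$, which does not depend on $\theta$. By (\ref{eq_crucial}), some solution with $Y(t_0)\in(0,\frac4{15})$ has its asymptotic vector in $\zeta$. By Lemma \ref{lem_asymptotic}, the only solutions with asymptotic vector in $\zeta$ are its multiples. The claim now follows from (\ref{eq_avoid}).
\end{proof}

By Lemma \ref{lem_asymptotic} and compactness of the circle, there is $g_1\in(g_0,1)$ such that
\begin{equation} \label{eq_omitted}
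z_{\mathrm N}(g,\theta)\notin\zeta ,\quad z_{\mathrm D}(g,\theta)\notin\zeta\qquad\mbox{for all }g\in[g_0,g_1)\mbox{ and all }\theta .
\end{equation}
This is the constant $g_1$ in Theorem \ref{thm_scaled} and Proposition \ref{prop_model}.

\subsection{Proof of Proposition \ref{prop_model}} \label{subsec_model}

Fix $g\in(g_0,g_1)$. Now $\omega>0$, so the group $\ee^{\tau N}$ is periodic with period $2\pi/\omega$ and acts transitively on the lines through the origin. For $\kappa>0$ put $\tau_\kappa:=-\frac12\log\kappa$, so that $\kappa^2t=\ee^{4(\tau-\tau_\kappa)}$. We first confine bounded solutions to the cone
\begin{equation*}
\mathcal{C}:=\{w\in\R^2:w_1w_2\leq0\} .
\end{equation*}

\begin{lemma} \label{lem_cone}
For all sufficiently small $\kappa>0$ and all $\theta$, every bounded real solution of (\ref{eq_model}) satisfies $w(\tau)\in\mathcal{C}$ for $\tau\geq\tau_\kappa$.
\end{lemma}

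\begin{proof}
For $\tau\geq\tau_\kappa$ we have $\kappa^2t\geq1$. If $\kappa$ is small, (\ref{eq_averaged}) gives
\begin{equation} \label{eq_conecond}
\frac{\ud}{\ud\tau}(w_1w_2)=w_2^2+(8\kappa^2t-\omega^2)w_1^2+O(\kappa^2)\|w\|^2\geq\frac12\|w\|^2\geq w_1w_2 .
\end{equation}
If $w_1w_2$ were positive at some $\tau\geq\tau_\kappa$, it would thus tend to infinity. On the other hand, $\psi$ and $\psi'$ are bounded, so $v_1=O(t^{-1/4})$ and $v_2=O(t^{1/4})$. As $Q$ is lower triangular, the same bounds hold for $w_1$ and $w_2$. Hence $w_1w_2$ is bounded.
\end{proof}

{\em The complement of $\B(g)$ accumulates at zero.} Let $\Psi$ be the fundamental matrix determined by
\begin{equation} \label{eq_Psi}
\frac{\ud\Psi}{\ud\sigma}=\big(N+8\ee^{4\sigma}L\big)\Psi ,\qquad\lim_{\sigma\to-\infty}\big(\Psi(\sigma)-\ee^{\sigma N}\big)=0 .
\end{equation}
It exists because $\ee^{\sigma N}$ is bounded and $\ee^{4\sigma}$ is integrable at $-\infty$. We have $\det\Psi=1$, and $\Psi^{\pm1}$ is bounded on each half-line $(-\infty,R]$.

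By the computation in (\ref{eq_conecond}), a solution $\Psi(\sigma)u$ that stays in $\mathcal{C}$ for all $\sigma\geq0$ belongs to $L^2(0,\infty)$. Two independent solutions cannot both do so, since their determinant is a non-zero constant. Hence there is a line $\zeta_0$ through the origin such that
\begin{equation} \label{eq_weylline}
\Psi(\sigma)u\in\mathcal{C}\mbox{ for all }\sigma\geq0\quad\Longrightarrow\quad u\in\zeta_0 .
\end{equation}
Choose $\tau_*$ with $\ee^{\tau_*N}\zeta=\zeta_0$. Put $\tau_j:=\tau_*+2\pi j/\omega$ and $\kappa_j:=\ee^{-2\tau_j}$, so that $\tau_{\kappa_j}=\tau_j$. We claim that $\kappa_j\notin\B(g)$ for all large $j$.

Suppose not. Along a subsequence, there are then $\theta_j\to\theta$ and bounded solutions of (\ref{eq_model}) with parameters $(\theta_j,\kappa_j)$, which are either all Neumann or all Dirichlet solutions. Let $w^{(j)}$ be the associated vectors. Let $w$ belong to the solution of the same type with parameters $(\theta,0)$, and let $z$ be its asymptotic vector. Define
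\begin{equation*}
u_j(\tau):=\ee^{-\tau_*N}\,\Psi(\tau-\tau_j)^{-1}\,w^{(j)}(\tau) .
\end{equation*}
For fixed $\tau'\geq1$, continuous dependence on parameters, (\ref{eq_Psi}), and $\ee^{\tau_jN}=\ee^{\tau_*N}$ give
\begin{equation*}
\lim_{j\to\infty}u_j(\tau')=\ee^{-\tau'N}w(\tau') .
\end{equation*}
Fix $\sigma\geq0$. By (\ref{eq_averaged}),
\begin{equation*}
\Big\|\frac{\ud u_j}{\ud\tau}\Big\|\leq C_\sigma\big(\ee^{-4\tau}+\kappa_j^2\big)\|u_j\| ,\qquad\tau'\leq\tau\leq\tau_j+\sigma .
\end{equation*}
The integral of the coefficient over this range is at most $C_\sigma\big(\ee^{-4\tau'}+\ee^{-4\tau_j}(\tau_j+\sigma)\big)$. Apply Gronwall's inequality, let $j\to\infty$, and then let $\tau'\to\infty$. This shows that $u_j(\tau_j+\sigma)\to z$, that is,
\begin{equation*}
w^{(j)}(\tau_j+\sigma)\to\Psi(\sigma)\,\ee^{\tau_*N}z .
\end{equation*}
By Lemma \ref{lem_cone}, the limit lies in $\mathcal{C}$ for every $\sigma\geq0$. So (\ref{eq_weylline}) gives $\ee^{\tau_*N}z\in\zeta_0$, and thus $z\in\zeta$. This contradicts (\ref{eq_omitted}) and proves the claim.

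\smallskip
{\em The set $\B(g)$ accumulates at zero.} Let $\mathcal{H}$ be the operator (\ref{eq_modelop}) on $L^2(\R)$ with $\theta=0$. The function $G(s):=g\int_s^\infty\cos(u^2/2)\,\ud u$ is $O(1/s)$ as $s\to\infty$. For real $f\in C_c^\infty(R,\infty)$, integration by parts gives
\begin{equation*}
\langle f,\mathcal{H}f\rangle=\int\big((f')^2+2Gff'\big)\geq-\int G^2f^2\geq-CR^{-2}\|f\|^2 .
\end{equation*}
The same holds on $(-\infty,-R)$. By Persson's theorem \cite{Persson}, the bottom of the essential spectrum is the limit, as $R\to\infty$, of the infimum of $\langle f,\mathcal{H}f\rangle$ over normalized test functions supported outside $[-R,R]$. Hence $\mathcal{H}$ has no negative essential spectrum.

By Lemma \ref{lem_asymptotic}, a non-trivial real solution with $\kappa=0$ satisfies $v=\ee^{\tau N}z+o(1)$ with $z\neq0$. Since $\omega>0$, it has infinitely many zeros. So there are infinitely many disjoint bounded open intervals that each contain two zeros. On each of them, the lowest Dirichlet eigenvalue of $\mathcal{H}$ is negative. By the min-max principle, $\mathcal{H}$ has infinitely many negative eigenvalues $-\kappa^2$, and these can accumulate only at zero. Their eigenfunctions lie in $H^2(\R)$ and are therefore bounded, so each such $\kappa$ belongs to $\B(g)$. \qed

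\section{Back to the lattice} \label{sec_end}

It remains to prove Theorem \ref{thm_scaled}. Suppose that it fails for some $J$ and $K$. For each $i\in\mathbb{N}$, there are then parameters $(\alpha,p/q,g)$ with $\varepsilon<1/i$ and $g\in J$ for which the conclusion with $c=1/i$ is false. On a subsequence, $g\to g_*\in J$. By Proposition \ref{prop_model}, we can choose
\begin{equation*}
0<\nu_0<\nu_1<\dots<\nu_{2K}
\end{equation*}
such that $\nu_k\in\B(g_*)$ exactly when $k$ is even.

Consider the rescaled spectra $\widehat\Sigma:=h^{-2}(\Sigma-2)$ along this subsequence. For even $k$, Proposition \ref{prop_transfer} (b) gives $\dist(\nu_k^2,\widehat\Sigma)\to0$. For odd $k$, there is $\eta>0$ such that eventually $\dist(\nu_k^2,\widehat\Sigma)\geq\eta$. Indeed, otherwise a subsequence would carry energies $2+h^2\kappa^2\in\Sigma$ with $\kappa\to\nu_k$, which Proposition \ref{prop_transfer} (a) excludes.

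For large $i$, the $K$ points $\nu_1^2,\nu_3^2,\dots,\nu_{2K-1}^2$ therefore lie in distinct gaps of $\widehat\Sigma$. These gaps have length at least $2\eta$ and are contained in $(0,\nu_{2K}^2+1)$. Since $h^2=2\pi|\delta|$, the conclusion of Theorem \ref{thm_scaled} holds with $c=1/i$ once $i$ is large. This contradiction proves Theorem \ref{thm_scaled}, and with it Theorem \ref{thm_main}. \qed

\end{document}
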